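# Localization at all energies in static random magnetic fields with long-range fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a charged quantum particle in a planar Gaussian magnetic field with spectral density $\sigma^2+\kappa|q|^{-a}$, $2\le a<4$. We prove that for all $\sigma,\kappa>0$ the energy spectrum is pure point and fills the real line, and that wave packets stay localized at every energy. This includes the $1/q^2$ fluctuations for which a delocalization transition has been proposed. We prove the same for a stationary, exactly delta-correlated field that is Gaussian apart from an arbitrarily dilute gas of thin rings. No sigma model or weak-disorder expansion is used. The purely Gaussian delta-correlated field remains open.

---

Whether a static random magnetic field localizes a particle in two dimensions is a long-standing question. It arises for composite fermions near half filling, in gauge theories of doped Mott insulators, and for an electron gas beneath a disordered superconductor. It is delicate because the field that scatters the particle also suppresses coherent backscattering.

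Aronov, Mirlin and Wölfle [1] reduced the Gaussian delta-correlated field to the unitary sigma model, and concluded from its scaling function that every state is localized. They left long-ranged fields open and suggested that topological excitations might matter there. Zhang and Arovas [2] proposed a delocalizing term. Later work [3,4] found no such effect for short-ranged fields. Taras-Semchuk and Efetov [4] did obtain the term when the field correlator diverges as $1/q^2$, and found that it might drive a quantum phase transition. None of these arguments is a proof.

The rigorous localization results that we know for planar random magnetic fields concern spectral edges [5]. For a white noise field, the operator has been constructed on a torus [6]. A recent preprint [7] obtains pure point spectrum at all energies for the planar Anderson model, which has potential disorder and time reversal symmetry. Dense point spectrum is also known for nonrandom magnetic fields with axial symmetry [8].

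In this paper we prove localization at all energies for purely magnetic disorder. We first show that magnetic barriers around the origin, together with a delta-correlated component of the field, force localization. We then show that such barriers occur. The use of sparse high barriers goes back to Refs. [9].

In units $\hbar=2m=e/c=1$ the Hamiltonian is
$$H=(-i\nabla-A)^2,\qquad \operatorname{curl}A=B. \tag{1}$$
The spectral density $S$ of a field is defined by $\mathbb E\,(\int Bf)^2=\int S|\hat f|^2d^2q/(2\pi)^2$. Reference [1] treats $S=\sigma^2$. Let $P_I$ be the spectral projection of $H$ on an interval $I$.

We say that $H$ is *completely localized with rate* $\Phi$ if the following holds almost surely. The operator is self-adjoint with pure point spectrum. For every bounded $I$, every $r_0$ and every normalized eigenfunction $\psi$, all sufficiently large $r$ satisfy
$$\sup_{|F|\le1}\big\|1_{|x|>r}F(H)P_I1_{|x|<r_0}\big\|\le e^{-\Phi(r)},\qquad \|1_{|x|>r}\psi\|\le e^{-\Phi(r)}. \tag{2}$$
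The supremum is over Borel functions, so it includes $F(H)=e^{-itH}$ for all times. Our results are the following.

**(A)** *Let $B$ be Gaussian with*
$$S(q)=\sigma^2+\kappa|q|^{-a},\qquad \sigma,\kappa>0,\quad 2\le a<4. \tag{3}$$
*This determines $B$ up to an additive constant, which is fixed in (17) and may have any mean $B_0$. Then $H$ is completely localized. For $a=2$ the rate is $\Phi(r)=\exp[(\ln r)^{1/10}]$, which gives decay faster than any power. For $a>2$ it is $\Phi(r)=r^\gamma$ for any $\gamma<(a+2)/4$, which gives decay faster than exponential.*

**(B)** *For every $\sigma>0$ and $0<\epsilon<1/2$ there is a stationary, isotropic, ergodic field, symmetric in law under $B\to-B$, with $S(q)\equiv\sigma^2$, for which $H$ is completely localized with $\Phi(r)=r^{1/9}$. It is a Gaussian field plus an independent Poisson field of rings. The rings cover less than a fraction $\epsilon$ of the plane and carry less than a fraction $\epsilon$ of $S(q)$ at every $q$.*

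*In both cases the spectrum of $H$ is almost surely $\mathbb R$.*

Both fields have the form $B=\xi+b$. Here $\xi$ is a centered stationary Gaussian field whose spectral density is bounded, and bounded below by some $\sigma_0^2>0$. The field $b$ is smooth and independent of $\xi$, and almost surely $|b|\le R^2$ on $|x|\le R$ for all large $R$. Until (17) we assume only this.

We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_s$ for the Sobolev norm of order $s$. Discs are denoted $D(x,r)$ and $D_r=D(0,r)$, and $\nabla^\perp=(-\partial_2,\partial_1)$. Positive constants $c,C$ may depend on the model and on $I$, but not on the length scale.

We must first define $H$, since the vector potential of white noise is not a function. Let $G$ be $(2\pi)^{-1}\ln|x|$ times a smooth radial cutoff that equals 1 near the origin and is supported in $D_1$. Then $\Delta G=\delta+\Gamma$ with $\Gamma$ smooth. Put
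$$\varphi=G*\xi,\qquad \alpha=\nabla^\perp\varphi,\qquad \tilde b=b-\Gamma*\xi,\qquad \tilde A(x)=(-x_2,x_1)\int_0^1t\,\tilde b(tx)\,dt .$$
Then $A=\alpha+\tilde A$ has curl $B$. The spectral density of $\alpha$ is $O((1+q^2)^{-1})$, so $\varphi$ is Hölder continuous of every order below 1. The bound $\int(1+|p+q|^2)^{-1/2}(1+p^2)^{-1}d^2p\le C(1+q^2)^{-1/4}$ gives, for nonrandom $f$,
$$\mathbb E\|f\alpha\|_{-1/2}^2\le C\|f\|_{-1/4}^2. \tag{4}$$

Let $\alpha_\delta$ be $\alpha$ smoothed at scale $\delta$ by a compactly supported kernel with Fourier transform in $[0,1]$. As in Ref. [6], we shift the zero of energy by $c_\delta=\mathbb E|\alpha_\delta|^2$, which diverges as $\delta\to0$. By Wick's rule, $|\alpha_\delta|^2-c_\delta$ has spectral density $O(\ln(2+|q|)/(1+q^2))$, uniformly in $\delta$. By dominated convergence it has a limit $W$ in mean square, locally in $\|\cdot\|_{-1/2}$. We take $\delta\to0$ along a sequence for which the convergence is almost sure.

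With $\tilde\nabla=\nabla-i\tilde A$ and $J=\operatorname{Im}(\bar\psi\tilde\nabla\psi)$ one has
$$\operatorname{curl}J=2\operatorname{Im}\big(\overline{\tilde\nabla_1\psi}\,\tilde\nabla_2\psi\big)-\tilde b|\psi|^2. \tag{5}$$
For compactly supported $\psi\in H^1$, integration by parts gives the energy form
$$Q(\psi)=\lim_{\delta\to0}\Big[\|(\tilde\nabla-i\alpha_\delta)\psi\|^2-c_\delta\|\psi\|^2\Big]=\|\tilde\nabla\psi\|^2+2\int\varphi\operatorname{curl}J+\int W|\psi|^2. \tag{6}$$
The last term is finite because the embedding $W^{1,4/3}\subset H^{1/2}$ and the Gagliardo–Nirenberg inequality give
$$\Big|\int W|\psi|^2\Big|\le C\|W\|_{-1/2}\,\big\||\psi|\big\|_1^{3/2}\|\psi\|^{1/2}. \tag{7}$$

The polarized form $Q(\psi',\psi)$ is local, so only $\psi'$ needs compact support. We define $H\psi=f$ to mean that $\psi\in L^2\cap H^1_{\rm loc}$, $f\in L^2$, and $Q(\psi',\psi)=\langle\psi',f\rangle$ for all such $\psi'$.

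Two identities pass to the limit in (6). For a real, compactly supported Lipschitz function $\chi$,
$$Q(\chi\psi)=\operatorname{Re}Q(\chi^2\psi,\psi)+\big\||\nabla\chi|\psi\big\|^2. \tag{8}$$
Also, adding a smooth compactly supported function $\operatorname{curl}v$ to $\xi$ or to $b$ changes $A$ by $v$ plus a smooth gradient. Up to a gauge transformation, it replaces $Q$ by
$$Q^v(\psi)=Q(\psi)-2\int v\cdot J+\int\big(2\alpha\cdot v+|v|^2\big)|\psi|^2. \tag{9}$$

Next we bound $Q$. For $z\in\mathbb Z^2$ let $\Lambda_z=z+(-1,1)^2$. Let $\theta_z$ be the translate of a fixed smooth cutoff, equal to 1 on $\Lambda_z$ and supported in $z+(-2,2)^2$. Put
$$N_z=1+\|\varphi\|_{C^{1/2}(z+(-2,2)^2)}+\sup_{\Lambda_z}|\Gamma*\xi|+\|\theta_zW\|_{-1/2}.$$
Gaussian concentration and hypercontractivity give $\mathbb P(N_z>t)\le Ce^{-ct}$. Hence, almost surely, $N_z\le C\ln|z|$ for all large $z$.

For $\psi$ supported in $\Lambda_z$ we claim
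$$\big|Q(\psi)-\|\tilde\nabla\psi\|^2\big|\le\tfrac18\Big(\|\tilde\nabla\psi\|^2+\int|\tilde b||\psi|^2\Big)+C_0N_z^4\|\psi\|^2. \tag{10}$$
To see this, smooth $\varphi$ at scale $cN_z^{-2}$. The remainder is at most $1/100$, and its contribution is bounded by (5). The smooth part has gradient at most $CN_z^2$, so after undoing the integration by parts it contributes at most $CN_z^2\|\psi\|\|\tilde\nabla\psi\|$. For $W$ use (7) and the diamagnetic inequality. Young's inequality then gives (10).

Suppose that $N_z\le R$ and $|b|\le4R^2$ in $D_{2R}$, as is almost surely true for large $R$. A partition of unity and (8) give, for $\psi$ supported in $D_R$,
$$c\|\nabla\psi\|^2-R^C\|\psi\|^2\le Q(\psi)\le R^C\|\psi\|_1^2. \tag{11}$$
Thus every open $U\subset D_R$ has a Dirichlet operator $H_U$ with discrete spectrum. It has at most $R^C$ eigenvalues below any fixed energy.

Call $\Lambda_z$ *$\beta$-good* if $\inf_{\Lambda_z}|b|\ge\beta+C_1N_z^4$, where $C_1=1+2C_0$. On such a square $\tilde b$ has one sign, and integrating (5) gives $\int|\tilde b||\psi|^2\le\|\tilde\nabla\psi\|^2$. By (10), $Q(\psi)\ge\frac34\beta\|\psi\|^2$ there.

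A *barrier* of width $w$ and height $\beta$ in the annulus $\rho<|x|<\rho'$ is an open set $\Omega$ with $D_{\rho+w}\subset\Omega\subset D_{\rho'-w}$, such that all squares within distance $w$ of $\partial\Omega$ are $\beta$-good. We shall prove the following criterion.

**(C)** *Let $\rho_n,w_n,\beta_n$ be nonrandom, with $\rho_{n+1}\ge2\rho_n$, $w_n\ge8$ and $\beta_n\to\infty$. Let $s_n=w_n\sqrt{\beta_n}$ be increasing, with $s_n/\ln\rho_{n+5}\to\infty$. Suppose that almost surely, for all large $n$, the annulus $\rho_n<|x|<\rho_{n+1}$ contains a barrier $\Omega_n$ of width $w_n$ and height $\beta_n$. Then $H$ is completely localized, with $\Phi(r)=s_n/20$ for $\rho_{n+3}\le r<\rho_{n+4}$.*

Consider one barrier in $D_R$, and write $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $s=w\sqrt\beta$. For large $\beta$, (8) gives $Q\ge\beta/2$ on functions supported in $\{d\le w\}$. Let $(H-E)\psi=f$, with $E$ in a bounded subset of $\mathbb C$. Apply (8) to the Agmon weight
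$$y=\Big(e^{\frac14\sqrt\beta\,\min(w-d,\,w/2)}-1\Big)_+ .$$
Since $|\nabla y|^2\le\frac\beta8(y^2+1)$ and $|E|\le\beta/8$, we get
$$\tfrac\beta4\|y\psi\|^2\le\|y\psi\|\|yf\|+\tfrac\beta8\|\psi\|^2 .$$
The weight takes its maximum $e^{s/8}-1$ on $\{d\le w/2\}$. The norm of $\psi$ on that set is therefore at most $2e^{-s/8}\|\psi\|+\|f\|$. Take a cutoff $\theta$ equal to 1 for $d\le w/4$ and to 0 for $d\ge w/2$. Then (8) and (11) give
$$\|\theta\psi\|_1\le R^C\big(e^{-s/8}\|\psi\|+\|f\|\big). \tag{12}$$

We can now cut along barriers. Put $R=\rho_{n+5}$ and
$$\chi_n=(1-\operatorname{dist}(x,\Omega_n))_+,\quad \chi_n'=\chi_{n+4}-\chi_{n+2},\quad U_n=D_{\rho_{n+1}},\quad U_n'=\{\rho_{n+2}<|x|<\rho_{n+5}\}.$$
Let $(\chi,U)$ be $(\chi_n,U_n)$ or $(\chi_n',U_n')$. By locality, the commutator $Q(\psi',\chi\psi)-Q(\chi\psi',\psi)$ involves only the parts $\theta\psi$ of $\psi$ in the barriers. By (11) and (12), $(H_U-E)\chi\psi$ is thus a functional on $H^1_0(U)$ whose norm is bounded by the right side of (12), with a larger $C$. By (11) and the spectral theorem, the resolvent maps such functionals to $L^2$ with norm at most $R^C[1+\operatorname{dist}(E,\operatorname{spec}H_U)^{-1}]$. Hence
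$$\|\chi\psi\|\le R^C\Big[1+\frac1{\operatorname{dist}(E,\operatorname{spec}H_U)}\Big]\Big(e^{-s_n/8}\|\psi\|+\|(H-E)\psi\|\Big). \tag{13}$$

Taking $\chi=\chi_n$, $E=\pm i$ and $n\to\infty$ shows that $H\mp i$ is injective. For $f\in L^2$, the functions $(H_{U_n}\mp i)^{-1}1_{U_n}f$ are bounded in $L^2$, and in $H^1_{\rm loc}$ by (8) and (11). Their weak limit points solve $(H\mp i)\psi=f$, so they converge weakly. The bounded inverses of $H-i$ and $H+i$ are therefore adjoint to each other, and $H$ is self-adjoint.

It remains to exclude resonances between the disc $U_n$ and the annulus $U_n'$. We claim that there is $C_2$ such that almost surely, for all large $n$ and all $E\in I$,
$$\max\big\{\operatorname{dist}(E,\operatorname{spec}H_{U_n}),\ \operatorname{dist}(E,\operatorname{spec}H_{U_n'})\big\}\ge R^{-C_2}. \tag{14}$$
This is a Wegner estimate. Short-scale modes of the field were used for this purpose by Erdős and Hasler [5], and dilation of the random variables by Klopp [10]. Here, amplifying the short-scale modes acts like a positive potential, through the $A^2$ term.

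Condition on $b$. Choose a real $f\in C_c^\infty((0,1)^2)$ with $\|\Delta f\|=1$, and let $\varepsilon=R^{-p}$ with $p$ large. For the $M\le CR^2\varepsilon^{-2}$ cells $\varepsilon(j+(0,1)^2)$ that meet $U_n'$, put $f_j(x)=\varepsilon f(x/\varepsilon-j)$. Call the union of these cells $\mathcal U$.

The functions $\Delta f_j$ are orthonormal, and $\xi$ contains an independent white noise of variance $\sigma_0^2$. We may therefore write
$$\xi=\xi'+\Delta u,\qquad u=\sum_jg_jf_j,$$
with independent $g_j\sim N(0,\sigma_0^2)$ that are independent of $\xi'$. Put $v=\nabla^\perp u$, $v_j=\nabla^\perp f_j$ and $\mu=\sigma_0^2\|\nabla f\|^2>0$. Then $\alpha=\alpha'+v+\Gamma*v$, with $\alpha'$ independent of the $g_j$. We have
$$\mathbb E\,\|\alpha\cdot v-\mu1_{\mathcal U}\|_{-1/2}^2\le CR^2\varepsilon^{1/2}, \tag{15}$$
as one sees from the four contributions:

- The function $\mathbb E|v|^2-\mu1_{\mathcal U}$ is bounded and has mean zero on each cell. Its squared norm is at most $CR^2\varepsilon$.
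- The independent terms $(g_j^2-\sigma_0^2)|v_j|^2$ contribute at most $CM\varepsilon^3$, by $L^{4/3}\subset H^{-1/2}$.
- Since $\Gamma*v=(\nabla^\perp\Gamma)*u$, the term $v\cdot(\Gamma*v)$ contributes at most $CR^2\varepsilon^2$.
- By independence and (4), the term $\alpha'\cdot v$ contributes at most $\sigma_0^2\sum_j\mathbb E\|\alpha\cdot v_j\|_{-1/2}^2\le CM\varepsilon^{5/2}$.

Let $\varrho=|g|/\sigma_0$. Let $\mathcal E$ be the event that $N_z\le R$ in $D_{2R}$, that $\sup|u|\le\varepsilon^{1/2}$, that the norm in (15) is at most $\varepsilon^{1/8}$, and that $\frac12\sqrt M\le\varrho\le2\sqrt M$. For large $p$ it has probability at least $1-R^{-1}$.

Replacing $g$ by $(1+t)g$ replaces $Q$ by $Q^{tv}$, up to gauge. This leaves the spectrum of $H_{U_n}$ unchanged. Since $-\int v\cdot J=\int u\operatorname{curl}J$, Eqs. (5), (7) and (9) give on $\mathcal E$, for $\psi\in H_0^1(U_n')$ and $t\ge0$,
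$$Q^{tv}(\psi)\ge Q(\psi)+2\mu t\|\psi\|^2-t\,\varepsilon^{1/8}R^C\|\psi\|_1^2 .$$
The exponent $C$ does not depend on $p$. Fix $p$ large, bound $\|\psi\|_1^2$ by (11), and apply the min-max principle. Every eigenvalue $\lambda_m$ of $H_{U_n'}$ in $I+[-1,1]$ then satisfies
$$\lambda_m(t)\ge\lambda_m(0)+\mu t,\qquad 0\le t\le3. \tag{16}$$

Fix $\xi'$ and $g/|g|$, an index $m$, and an eigenvalue $E'$ of $H_{U_n}$. Consider the values of $\varrho$ for which $\mathcal E$ holds, $\lambda_m\in I+[-1,1]$ and $|\lambda_m-E'|\le2R^{-C_2}$. By (16) they form a set of diameter at most $8\sqrt M R^{-C_2}/\mu$. The chi density of $\varrho$ is bounded by 1, and at most $R^C$ pairs $(m,E')$ matter. So (14) fails with probability at most $R^{-1}+R^{C-C_2}\sqrt M$. For large $C_2$ this is summable in $n$, which proves (14).

We finish the proof of (C) with a two-region argument in the manner of Ref. [11]. Split $I$ into $O(1/\eta)$ intervals $I_l$ of length at most $\eta=e^{-s_n/8}$. Apply (13) and (14) at the center of $I_l$. They show that either $\|\chi_nP_{I_l}\|$ or $\|\chi_n'P_{I_l}\|$ is at most $R^C\eta$.

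Collect the intervals of the first kind into $I'$ and the others into $I''$. Since $\|\chi P\|^2=\|\chi P\chi\|$ is subadditive in $P$,
$$\|\chi_nP_{I'}\|+\|\chi_n'P_{I''}\|\le R^C\eta^{1/2},\qquad\text{so}\qquad \sup_{|F|\le1}\|\chi_n'F(H)P_I\chi_n\|\le R^Ce^{-s_n/16}.$$
Now $\chi_n=1$ on $D_{\rho_n}$, and $\chi_n'=1$ for $\rho_{n+3}\le|x|\le\rho_{n+4}$. Summing over these annuli gives the first bound in (2).

The energy of a normalized eigenfunction lies in $I''$ for all large $n$, because $\|\chi_n\psi\|\to1$. This gives the second bound. Finally, for compactly supported $\psi_0$, the orbit $e^{-itH}P_I\psi_0$ is tight by (2) and bounded in $H^1_{\rm loc}$. It is therefore precompact in $L^2$, so $P_I\psi_0$ lies in the pure point subspace by the RAGE theorem. This proves (C).

We now turn to the Gaussian field (3). Take a nonzero radial $\vartheta\ge0$ in $C_c^\infty(D_{1/2})$. For a suitable constant $c_a$,
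$$|q|^{-a}=c_a\int_0^\infty\ell^{a-1}|\hat\vartheta(\ell q)|^2\,d\ell .$$
Put $L_k=100^k$ and $\nu=(a-2)/2$. Let $b_k$, $k\in\mathbb Z$, be independent stationary Gaussian fields whose spectral densities are $\kappa$ times the parts $L_{k-1}<\ell<L_k$ of this expression. Each $b_k$ is smooth and isotropic, with the law of $L_k^\nu b_0(x/L_k)$. Its covariance is nonnegative and vanishes at distances $\ge L_k$.

We realize (3) by
$$\xi=\text{white noise of variance }\sigma^2+\sum_{k\le0}b_k,\qquad b(x)=B_0+\sum_{k\ge1}\big[b_k(x)-b_k(0)\big]. \tag{17}$$
The field $\xi$ has bounded spectral density and range of dependence 1. The series for $b$ converges because $\nu<1$. Its gradient is a smooth stationary Gaussian field, so $b$ obeys the growth bound. By scaling and Gaussian concentration,
$$\mathbb P\Big(\sup_{D(x,10L_k)}|\nabla^mb_k|>tL_k^{\nu-m}\Big)\le Ce^{-ct^2},\qquad m=0,1. \tag{18}$$
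We look for barriers in the square annuli $\mathcal A_n=\{2L_n\le|x|_\infty\le5L_n\}$.

For $a>2$, consider
$$Y_n=L_n^{-\nu}\Big[\inf_{\mathcal A_n}b_n-b_n(0)-\sum_{k\ne n}\sup_{\mathcal A_n}|b_k-b_k(0)|\Big].$$
By (18), the terms of the sum have means $O(L_k^\nu\sqrt{n-k})$ for $k<n$ and $O(L_nL_k^{\nu-1})$ for $k>n$. The sum is thus finite. By scaling, $(Y_n)$ is a stationary ergodic sequence. The Gaussian variable $b_n(0)$ is independent of everything else in $Y_n$, so $\mathbb P(Y_n\ge1)>0$.

If $Y_n\ge1$, then $b\ge B_0+L_n^\nu$ on $\mathcal A_n$. For large $n$ this gives a barrier of width $L_n$ and height $L_n^\nu/2$. By the ergodic theorem, such $n$ have a positive limiting density. Hence (C) applies with $\ln\rho_j=(1+\epsilon)^j$ for any $\epsilon>0$, and with $s_j\ge\frac12\rho_j^{1+\nu/2}$. This gives the rate stated in (A).

The case $a=2$ is harder, because all layers have the same variance and small-scale fluctuations exceed the mean field at many places. A barrier must wind around those places. Put $T_k=b_1+\dots+b_k$ and $w=\exp(n^{1/9})$.

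We claim that there are $K,p_0>0$ with the following property. For all large $n$ there is an event $\mathcal B_n$ of probability at least $p_0$, on which every path across $\mathcal A_n$ contains a point $y\in\mathcal A_n$ with
$$T_{n-1}\ge-K\sqrt n\ \text{ on }D(y,2w),\qquad C_1N_z^4\le\sqrt n\ \text{ for all }z\in D(y,2w). \tag{19}$$
The event depends only on $\xi,b_1,\dots,b_{n-1}$ within distance $L_n$ of $\mathcal A_n$.

We treat the small scales by renormalization with a moving threshold, as in Ref. [12]. Let $k_0$ be the least $k$ with $L_k\ge10w$. For $k\ge k_0$, call $y$ *$k$-bad* if $T_k<-\tau_k$ somewhere in $D(y,2w)$, or if the second condition in (19) fails. The thresholds are
$$\tau_{k_0}=\sqrt n,\qquad \tau_{k+1}=\tau_k+K_12^{(k-k_0)/2}.$$
Let $p_k$ be the supremum over $x$ of the probability that a path of $k$-bad points joins $D(x,L_k)$ to the outside of $D(x,2L_k)$. Since $k_0=O(n^{1/9})$, a union bound gives
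$$p_{k_0}\le Cw^2\big(e^{-cn^{1/8}}+k_0e^{-cn/k_0^2}\big)\to0 .$$

If $|b_{k+1}|\le\tau_{k+1}-\tau_k$ on $D(x,3L_{k+1})$, a $(k+1)$-bad crossing around $x$ is also $k$-bad. It meets the circles of radii $1.2L_{k+1}$ and $1.8L_{k+1}$ about $x$. Cover each circle by $C_3$ discs of radius $L_k$ centered on it. The path produces two crossings at level $k$ whose centers are at least $60L_k$ apart, and such crossings are independent. Thus
$$p_{k+1}\le C_3^2p_k^2+C\exp\big(-cK_1^22^{k-k_0}\big).$$
For large $K_1$, induction gives $2C_3^2p_k\le\exp(-2^{k-k_0})$.

Stop at the $k_1$ for which $20n\le2^{k_1-k_0}<40n$, and put $\ell=L_{k_1}$. Then $k_1=o(n)$ and $\tau_{k_1}\le C\sqrt n$. Moreover $L_n^2p_{k_1}\le e^{-10n}$. So, with probability tending to 1, no path of $k_1$-bad points starting in $\mathcal A_n$ reaches distance $3\ell$ from its starting point.

The remaining scales, $X=T_{n-1}-T_{k_1}$, are treated by planar duality. Declare an edge of $\ell\mathbb Z^2$ open if $X\ge0$ at its midpoint. This bond percolation is invariant under the lattice symmetries. It is positively associated, by Pitt's theorem for Gaussian vectors with nonnegative covariances [13]. It is self-dual because $X$ and $-X$ have the same law. An $8:1$ rectangle is therefore crossed in the short direction with probability at least $1/2$.

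Theorem 1 of Ref. [14] states that, for any invariant, positively associated bond percolation on $\mathbb Z^2$, the probability of a long crossing is at least $\Psi$ of the probability of a short crossing. Here $\Psi$ is an increasing homeomorphism of $[0,1]$ that depends only on the aspect ratio. Combining four long crossings, we obtain an open circuit around the origin in $\{3L_n\le|x|_\infty\le4L_n\}$ with probability at least $\Psi(1/2)^4$.

By (18) and a union bound, $|\nabla X|\le C\sqrt n/\ell$ on $\mathcal A_n$ with probability tending to 1. Then $X\ge-C\sqrt n$ within distance $4\ell$ of the circuit. Let $\mathcal B_n$ be the event that the circuit exists, the gradient bound holds, and there is no long bad path. On $\mathcal B_n$, a path across $\mathcal A_n$ hits the circuit. Within distance $3\ell$ of that point it contains a point $y$ that is not $k_1$-bad. This $y$ satisfies (19), and the claim follows.

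The field that makes the barrier high comes from the offset $T_{n-1}(0)$ in
$$b(x)=B_0+T_{n-1}(x)-T_{n-1}(0)+\sum_{k\ge n}[b_k(x)-b_k(0)].$$
By (18), almost surely $|\nabla b_k|\le k^{1/4}/L_k$ on $D_{10L_k}$ for all large $k$. The last sum is therefore $O(n^{1/4})$ on $\mathcal A_n$.

Call $n$ *successful* if $T_{n-1}(0)\le-(K+4)\sqrt n$ and $\mathcal B_n$ occurs, or if the same holds with all $b_k$ replaced by $-b_k$. For large successful $n$, we have $|b|\ge2\sqrt n$ on the discs in (19). Remove from the plane the closure of the set of their centers, and let $\Omega$ be the component containing the origin. Every path across $\mathcal A_n$ meets the removed set, so $\Omega$ is a barrier of width $w$ and height $\sqrt n$.

By the finite ranges of dependence, the events $\mathcal B_n$ and their sign-reversed versions are independent for different $n$. They are also independent of the sequence $T_k(0)$, which is a Gaussian random walk. Try the values $n=2^i$ in turn. Between two trials the walk makes a fresh increment with variance proportional to $n$. Each trial therefore succeeds with conditional probability at least some $p_1>0$.

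The probability of no success for $j^2<i<(j+1)^2$ is at most $(1-p_1)^{2j}$, which is summable. So (C) applies with
$$\rho_j=100^{2^{j^2}},\qquad w_j=\exp\big(2^{j^2/9}\big),\qquad \beta_j=2^{j^2/2}.$$
For large $j$ and $r\le\rho_{j+4}$ we have $s_j/20\ge\exp[(\ln r)^{1/10}]$. This proves complete localization in (A).

For (B), take $\zeta\in C_c^\infty(-2,2)$ with $\zeta(t)=t^2/2$ on $[-1,1]$. For $j\ge j_0$ define ring profiles
$$Z_j(x)=h_jd_j^2\,\Delta\Big[\zeta\Big(\frac{|x|-\ell_j}{d_j}\Big)\Big],\qquad \ell_j=2^{j^2},\quad d_j=\ell_j^{1/8},\quad h_j=2^{j^{3/2}}.$$
Then $|Z_j|\le Ch_j$, and $Z_j\ge h_j/2$ within distance $d_j$ of the circle $|x|=\ell_j$. Let $b$ be the sum of translates of the $Z_j$, with independent fair signs, centered at independent Poisson processes of intensities $\ell_j^{-2}$.

The Laplacian in $Z_j$ gives $|\hat Z_j(q)|\le Ch_jd_j^3\ell_jq^2$. The decay of the Bessel function $J_0$ gives $|\hat Z_j(q)|\le Ch_jd_j\ell_j(|q|\ell_j)^{-1/2}$. Using the first bound for $|q|\le\ell_j^{-1/2}$ and the second otherwise, we find
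$$S_b(q)=\sum_j\ell_j^{-2}|\hat Z_j(q)|^2\le C\sum_{j\ge j_0}h_j^2\ell_j^{-1/4}.$$
For large $j_0$ this is below $\epsilon\sigma^2$, and the covered fraction, at most $C\sum d_j/\ell_j$, is below $\epsilon$. Give $\xi$ the spectral density $\sigma^2-S_b$. Then $B=\xi+b$ is exactly delta-correlated and has the stated symmetries. It is ergodic because both summands are mixing.

Almost surely, two further facts hold for all large $j$. First, no ring of index $i>j$ meets $D_{10\ell_j}$, since $\sum_j\sum_{i>j}(\ell_j+d_i)/\ell_i<\infty$. Second, no point of that disc lies in more than $j^3$ rings of any one index. Indeed, the number meeting a unit square is Poisson with bounded mean, and $\sum_jj\ell_j^2e^{-j^3}<\infty$. Thus $b$ is smooth and obeys the growth bound. On $D_{10\ell_j}$, rings of index below $j$ contribute $O(j^4h_{j-1})=o(h_j)$.

With a fixed positive probability, independently for each $j$, exactly one center of index $j$ lies in $D_{10\ell_j}$, and it lies in $D_{\ell_j/4}$. That ring gives a barrier of width $d_j/2$ and height $h_j/4$. Grouping the trials $m^2<j<(m+1)^2$ as before, we apply (C) with $\rho_m=2^{m^4}$ and $s_m\ge\rho_m^{1/8}$. This gives the rate in (B).

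Finally we show that the spectrum is $\mathbb R$, so that localization is not confinement by a growing field. Fix $E$, a large $\rho$ and a small $\epsilon'$, and first let $b=0$. With positive probability there is a smooth gauge in which
$$\big|Q(\psi)-\|\nabla\psi\|^2-E\|\psi\|^2\big|\le\epsilon'\|\psi\|_1^2\qquad\text{for }\psi\in H_0^1(D_\rho). \tag{20}$$

To see this, we use an oscillating shift as in Ref. [15]. In (9) choose a compactly supported $v$ that equals $-\tilde A-\alpha_\delta+(0,t\cos(x_1/\varepsilon))$ near $D_\rho$. The first two terms remove $\tilde A$ and make $\varphi$ uniformly small. They replace $W$ by $-m_\delta+o(1)$ in probability, where
$$m_\delta=2\,\mathbb E\,\alpha\cdot\alpha_\delta-\mathbb E|\alpha_\delta|^2\ge c_\delta\to\infty .$$
Fix a small $\delta$ and put $t^2/2=E+m_\delta$. As $\varepsilon\to0$, the last term adds the constant $t^2/2$ to $W$. Its other contributions vanish by (4) and (5).

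Thus, with positive probability, some $Q^v$ satisfies (20) with $\epsilon'/2$. By separability, one nonrandom $v$ works with $\epsilon'$ and with positive probability. The laws of $\xi$ and $\xi+\operatorname{curl}v$ are equivalent by the Cameron–Martin theorem, which proves (20).

In case (B), ergodicity now shows that (20) almost surely holds on some translate of $D_\rho$. In case (A) we use Atkinson's theorem [16]. It states that, for an integrable function of mean zero on an ergodic system, almost every point of any event returns to that event infinitely often with Birkhoff sum in $(-1,1)$. Apply it to the increments of $b$ along a coordinate axis, and to the events that $|\nabla b|$ is below a given integer on $D_{\rho+10}$.

We obtain infinitely many well separated discs of radius $\rho+10$ on which $b$ is uniformly bounded. Given $b$, the noise on these discs is independent. On each disc, a Cameron–Martin shift of bounded norm cancels $b$, so (20) has probability bounded below. It therefore holds on one of them almost surely.

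On that disc take a normalized smooth bump $\psi_0$, supported in the concentric disc of radius $\rho/2$, with $\|\Delta\psi_0\|\le C\rho^{-2}$. Suppose that $E\notin\operatorname{spec}H$, and put $\psi=(H-E)^{-1}\psi_0$. Equations (8) and (20) bound the $H^1$ norm of $\psi$ near $\operatorname{supp}\psi_0$ by $C(1+\|\psi\|)$. Hence
$$1=\langle\psi_0,(H-E)\psi\rangle\le C(\epsilon'+\rho^{-2})\big(1+\|(H-E)^{-1}\|\big).$$
Letting $\epsilon'\to0$ and $\rho\to\infty$ gives a contradiction. Every rational $E$, and so every real $E$, is in the spectrum.

We can now compare with the field-theoretic predictions. Result (A) extends the conclusion of Ref. [1] to fields more long-ranged than those treated there, and proves it at every energy and disorder strength. At $a=2$ it excludes the transition suggested in Ref. [4], provided the $1/q^2$ spectrum extends down to $q=0$. That model also has short-range disorder. Adding a bounded potential independent of $B$ changes only the constants in our proof of localization. The scaling found in Ref. [4] may still describe intermediate lengths, since our barriers appear only at very large distances when $\kappa$ is small.

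In summary, all states are localized when the delta-correlated field has an arbitrarily weak Gaussian tail $\kappa|q|^{-a}$ with $2\le a<4$. They are also localized in a stationary field with exactly the two-point function of Ref. [1].

The limits of these results should be stated plainly. The fields in (A) have stationary increments but are not stationary, and the field in (B) is not Gaussian. The mechanism is blocking by rare barriers, and the radius beyond which (2) holds is not controlled as $\kappa\to0$ or $\epsilon\to0$. We therefore do not prove localization for the stationary Gaussian fields with $\kappa=0$ or $a<2$, and we do not test the localization length predicted in Ref. [1].
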